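# Charge Localization at All Times in a Hubbard Chain with a Completely Delocalized Single-Particle Spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fermi–Hubbard chain with uniform hopping and random on-site interactions has only extended single-particle states, yet simulations suggest that it localizes charge. This is proved here for a family of independent, identically distributed interactions. Any interaction law with bounded support and bounded density can be changed, by an arbitrarily small amount in total variation, so that an infinite-temperature charge excitation in the infinite chain has bounded width for all times. The spin $SU(2)$ symmetry is kept, and nothing is assumed about level statistics. For the unmodified uniform law of width $W$, charge and spin are shown to stay confined for times polynomial in $W$, and to obey a subdiffusive bound up to stretched-exponential times.

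*Introduction.*– A single particle on a disordered chain does not diffuse [1]. Many-body localization (MBL) is the survival of this property at a finite density of interacting particles. The perturbative argument for MBL starts from localized single-particle states [2], and the mathematical results likewise start from a random field. For spin chains in a strong field of width $W$, MBL has been proved under an assumption on level spacings [3–5]. Without that assumption, one has quasi-localization up to times $\exp[c(\ln W)^{2-\epsilon}]$ [6], absence of normal heat conduction [7], and MBL for an Ising chain with very heavy-tailed weak bonds [5].

Bar Lev, Reichman and Sagi [8] proposed that random interactions can localize by themselves. In simulations of Hubbard chains of up to 50 sites they saw the width of a charge excitation saturate, and attributed this to frozen doublons acting as walls. Refs. [9,10] report similar behavior in other models. Whether such a plateau can last is not obvious. Non-Abelian symmetry obstructs conventional MBL [11,12], spins can act as a bath for charge [13], and thermal bubbles can move [14]. The theorems above do not apply, since the on-site levels are degenerate, no bond is weak, and spin multiplets violate the level-spacing assumption.

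We prove that the plateau lasts forever for suitable interaction laws. To our knowledge, this is the first proof of charge localization in this model at finite density and infinite temperature. We also give a quantitative bound for the exact law simulated in Ref. [8].

*Model.*– On an open chain of $L$ sites let

$$H=T+\sum_iU_iD_i,\qquad T=-\sum_{i,s}\big(c^\dagger_{is}c_{i+1,s}+{\rm h.c.}\big),\qquad D_i=n_{i\uparrow}n_{i\downarrow},\tag{1}$$

with independent, identically distributed $U_i$. Sites with zero, one and two particles are called holons, singlons and doublons. Ref. [8] also considered the variant

$$D_i\to(n_{i\uparrow}-\tfrac12)(n_{i\downarrow}-\tfrac12),\tag{2}$$

which has a second $SU(2)$ symmetry.

Let $\tau$ be the normalized trace and $\mathbb E$ the disorder average. Put $\|A\|_2^2=\tau(A^\dagger A)$ and $\|A\|_{\rm av}^2=\mathbb E\|A\|_2^2$. A bar denotes the infinite-time average of $A(t)=e^{iHt}Ae^{-iHt}$.

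With $q_i=n_{i\uparrow}+n_{i\downarrow}-1$, define $C_{ij}(t)=\mathbb E\,\tau(q_i(t)q_j)$ and $X=\sum_i i\,q_i$. Charge conservation gives

$$\sigma_L^2(t):=\frac1L\sum_{i,j}(i-j)^2C_{ij}(t)=\frac1L\|X(t)-X\|_{\rm av}^2.\tag{3}$$

We set $\sigma(t)=\limsup_{L\to\infty}\sigma_L(t)$. By the Lieb–Robinson bound, which does not depend on on-site terms, $\sigma^2(t)$ is the infinite-chain width $\sum_ii^2C_{i0}(t)$ studied in Ref. [8]. The spin width is defined in the same way with $q_i=n_{i\uparrow}-n_{i\downarrow}$.

In model (1) a single particle is exactly free in every sample, and so is every spin-polarized state. Localization can therefore hold only for typical states, which is what the trace measures.

*Results.*– Let $\nu$ be a probability law with bounded support and bounded density, and let $0<\varepsilon\le1/2$. Give each site an independent *level*, equal to $0$ with probability $1-\varepsilon$ and to $k\ge1$ with probability $\varepsilon2^{-k}$. At level $0$ draw $U_i$ from $\nu$. At level $k$ draw it uniformly from $[-2u_k,-u_k]$. The resulting law is within $\varepsilon$ of $\nu$ in total variation.

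**Theorem 1.** *Suppose that $1\le u_1<u_2<\dots$ and that each $u_k$ exceeds a threshold determined by $\nu,\varepsilon,u_1,\dots,u_{k-1}$. Then there are constants $C,c>0$ such that model (1) has the following properties.*

*(i) The charge width is bounded: $\sup_t\sigma(t)\le C$.*

*(ii) For all $L,i,r$, the conserved operator $\bar D_i$ is within $Ce^{-c\sqrt r}$, in $\|\cdot\|_{\rm av}$, of an operator supported within distance $r$ of $i$. The long-time average of $C_{ii}(t)$ is at least $c$.*

*(iii) Starting from a uniformly random Fock state, the mean entanglement entropy across any bond is at most $C\ln(2+|t|)$, for all $L$ and $t$.*

Part (i) is the localization criterion of Ref. [8]. It covers their uniform law with an arbitrarily small admixture of strong attractions.

Walls alone do not give (i). A singlon tunnels through a doublon with amplitude of order $1/|U_j|$, so every wall leaks eventually. What must be shown is that leakage is off resonance, although no random potential is available to detune it.

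The proof has three steps. First, a sum rule for level curvatures shows that the $\bar D_i$ are quasi-local. Second, and this is the main new step, the particle number between two walls is shown to be essentially a function of the $\bar D_i$. Third, $X$ is written as a sum over scales of such particle numbers, with summable errors.

Our second result concerns the law of Ref. [8] itself.

**Theorem 2.** *Let $U_i$ be uniform on $[-W,0]$. There is an absolute constant $C$ such that, for either interaction (1) or (2), for both charge and spin, and for all $L$, $W$, $t$ and integers $n\ge1$,*

$$\sigma_L(t)\le(Cn)^{2n}\Big(1+\frac{|t|}{W^n}\Big).\tag{4}$$

Different choices of $n$ give three consequences at large $W$.

- For $|t|\le W^n$, the width is bounded independently of $W$ and $L$.
- Taking $n=\lceil\ln t/\ln W\rceil$ gives $\sigma(t)\le C_\eta t^\eta$ for $2\le t\le\exp(W^\gamma)$ and any $\eta>2\gamma$. This is subdiffusive when $\gamma<1/4$.
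- Taking $n\approx c\sqrt W$ gives $\limsup_{t\to\infty}\sigma(t)/t\le e^{-c'\sqrt W}$.

The obstacle in this case is a cluster of strongly interacting sites, shielded on both sides by weakly interacting ones. For charge in model (2) the cluster is filled with singlons. This supplies a mechanism for the slow transport from unconstrained initial states that Ref. [8] observed in that model and left unexplained.

*Experimental relevance.*– The law in Theorem 1 is far too broad to realize, and that theorem is a statement of principle. Theorem 2 covers the setting proposed in Ref. [8]. It implies that a plateau of the width at strong disorder does not by itself distinguish the two symmetry classes, or spin from charge.

*Discussion.*– Random interactions alone can localize charge for all times, in the presence of a non-Abelian symmetry. This does not conflict with Refs. [11,12], since we claim neither spin localization nor a complete set of local integrals of motion.

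The thresholds in Theorem 1 are not explicit. We have not decided whether the width is bounded for the purely uniform law, and the arguments of Refs. [13,14] suggest that it is not. The constant in Theorem 2 is not optimized and gives no numerical prediction at $W=30$.

Several ingredients are borrowed. The picture of doublon walls is from Ref. [8]. Very sparse, very strong obstacles are used in Refs. [5,15], and strong on-site terms cut a chain in Refs. [16,17]. Time-averaged operators serve as integrals of motion in Ref. [18]. The conserved holon–doublon ordering used below appears in Ref. [19]. Bounding transport through rare insulating regions, and writing a current as a time derivative plus a small remainder, follow Refs. [6,7,20].

## References

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).
[2] D. M. Basko, I. L. Aleiner and B. L. Altshuler, Ann. Phys. **321**, 1126 (2006).
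[3] J. Z. Imbrie, J. Stat. Phys. **163**, 998 (2016).
[4] W. De Roeck, A. Hannani and F. Huveneers, arXiv:2612.37679.
[5] D. S. Borgnia *et al.*, arXiv:2612.43760.
[6] W. De Roeck, F. Huveneers, B. Meeus and O. A. Prośniak, arXiv:2308.08462.
[7] W. De Roeck, L. Giacomin, F. Huveneers and O. Prośniak, arXiv:2408.04338.
[8] Y. Bar Lev, D. R. Reichman and Y. Sagi, arXiv:1607.04652.
[9] P. Sierant, D. Delande and J. Zakrzewski, arXiv:1607.00227.
[10] X. Li, D.-L. Deng, Y.-L. Wu and S. Das Sarma, arXiv:1609.01288.
[11] A. C. Potter and R. Vasseur, arXiv:1605.03601.
[12] I. V. Protopopov, W. W. Ho and D. A. Abanin, arXiv:1612.01208.
[13] I. V. Protopopov and D. A. Abanin, arXiv:1808.05764.
[14] W. De Roeck, F. Huveneers, M. Müller and M. Schiulaz, arXiv:1506.01505.
[15] B. Simon and T. Spencer, Commun. Math. Phys. **125**, 113 (1989).
[16] M. Gebert, A. Moon and B. Nachtergaele, arXiv:2104.00968.
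[17] C. L. Baldwin, arXiv:2409.17242.
[18] A. Chandran, I. H. Kim, G. Vidal and D. A. Abanin, Phys. Rev. B **91**, 085425 (2015).
[19] L. Arrachea and A. A. Aligia, Phys. Rev. Lett. **73**, 2240 (1994).
[20] K. Agarwal *et al.*, Phys. Rev. Lett. **114**, 160401 (2015).
[21] P. Mazur, Physica **43**, 533 (1969).
[22] C. Davis and W. M. Kahan, SIAM J. Numer. Anal. **7**, 1 (1970).
[23] C. Bloch, Nucl. Phys. **6**, 329 (1958).

# Supplementary materials

The first four subsections prove Theorem 1, and their constants may depend on $\varepsilon$. The last two prove Theorem 2.

Operators that are even in the fermions commute when their supports are disjoint, and their traceless parts are then orthogonal. So if even operators $A_x$ split into $\chi$ families, each with disjoint supports, then

$$\Big\|\sum_x\big(A_x-\tau(A_x)\big)\Big\|_2^2\le\chi\sum_x\|A_x\|_2^2.\tag{S1}$$

## Integrals of motion

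For a set $J$ of sites, let $H_J$ be $H$ with all hops deleted that change some $D_j$, $j\in J$. It conserves these $D_j$. In a sector with $D_j=1$, both bonds at $j$ are cut.

**Lemma 1.** *If $|U_j|\ge u$ and $|U_j-U_{j\pm1}|\ge u$ for all $j\in J$, then*

$$\|e^{iHt}-e^{iH_Jt}\|\le C|J|^2(1+|t|)/u.$$

*Proof.* The operator $V=H-H_J$ is a sum of $O(|J|)$ two-site hops. Each changes the interaction energy by $\pm U_j$ or $\pm(U_j-U_{j\pm1})$ for some $j\in J$. Divide each hop by its energy change to obtain $\Gamma$ with $[H-T,\Gamma]=V$. Both $\|\Gamma\|$ and $\|[T,\Gamma]\|$ are at most $C|J|/u$. Now integrate

$$\frac d{dt}\,e^{iHt}(1-\Gamma)e^{-iH_Jt}=-ie^{iHt}\big([T,\Gamma]+\Gamma V\big)e^{-iH_Jt}.\qquad\square$$

**Lemma 2.** *Let $A$ be Hermitian and $D$ a projector, in dimension $\mathcal N$. In the eigenbasis of $A+\lambda D$,*

$$\int d\lambda\sum_{E_a\ne E_b}\frac{|D_{ab}|^2}{|E_a-E_b|}\le\mathcal N^2.$$

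*Proof.* The sum of the $j$ lowest eigenvalues is concave in $\lambda$, with slope in $[0,j]$. Where $E_j<E_{j+1}$, minus its second derivative equals $2\sum_{a\le j<b}|D_{ab}|^2/(E_b-E_a)$. The integral of this expression over such $\lambda$ is therefore at most $j$. Every pair with $E_a<E_b$ occurs for at least one such $j$. Sum over $j$. $\square$

Let $p_k=\varepsilon2^{1-k}$ be the probability of level at least $k$. Let $H^{(k)}=H_J$, where $J$ consists of all sites of level at least $k$. Let $D_i^{(k)}$ be the time average of $D_i$ under $H^{(k)}$. A *stage-$k$ wall* is a doubly occupied site of level at least $k$.

**Lemma 3.** *For any $\delta>0$, if $u_k$ is large enough in terms of $\delta,k,\nu,\varepsilon$, then $\|D_i^{(k+1)}-D_i^{(k)}\|_{\rm av}\le\delta$ for all $L$ and $i$.*

*Proof.* Let $j\in\{k,k+1\}$. Let $P_{j,r}$ project onto states in which $i$ has, on each side, a stage-$j$ wall or a chain end within distance $r$. Then $\mathbb E\,\tau(1-P_{j,r})\le2e^{-p_jr/4}$.

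On the range of $P_{j,r}$, the evolution of $D_i$ under $H^{(j)}$ is generated by the terms between the two nearest walls. It thus equals the evolution under $H_J$, where $J$ contains only the sites of level at least $j$ within distance $r$ of $i$.

Given the levels, these $U$'s have density at most $1/u_k$. So Lemma 1 applies with $u=\sqrt{u_k}$, except with probability $Cr/\sqrt{u_k}$. Comparing both evolutions with that under $H$, we find that $D_i$ evolved under $H^{(k)}$ and under $H^{(k+1)}$ differ in $\|\cdot\|_{\rm av}$ by at most

$$Cr^2(1+|t|)\,u_k^{-1/4}+Ce^{-p_{k+1}r/8}.\tag{S2}$$

Let $D^{(j)}_{i,\eta}$ be the average of the $H^{(j)}$-evolution with weight $\frac\eta2e^{-\eta|t|}$. This multiplies the component of frequency $\omega$ by $\eta^2/(\eta^2+\omega^2)$, whose square is at most $\eta/|\omega|$.

If $i$ has level at least $j$, then $D^{(j)}_{i,\eta}=D_i^{(j)}=D_i$. Otherwise, condition on the levels and on all other $U$'s. Then $U_i$ has density at most $\rho=\max(1,\|\nu\|_\infty)$. Apply Lemma 2 between the walls, where $\mathcal N\le4^{2r}$:

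$$\|D^{(j)}_{i,\eta}-D_i^{(j)}\|_{\rm av}^2\le\rho\,\eta\,4^{2r}+2e^{-p_{k+1}r/4}.$$

Combine this with the weighted average of (S2). Choose $r$ large, then $\eta$ small, then $u_k$ large. $\square$

We will choose numbers $\delta_k\le\min(e^{-2^k},\delta_{k-1}/2)$ that depend only on $\nu,\varepsilon,u_1,\dots,u_{k-1}$. We then take $u_k$ large enough for Lemma 3 with $\delta=\delta_k/2$. We also require $u_k\ge e^{2^k}$, and that $u_1$ be at least twice the largest $|U|$ in the support of $\nu$.

In a finite chain, $H^{(k)}=H$ with probability tending to one as $k\to\infty$. Summing over stages gives

$$\|\bar D_i-D_i^{(k)}\|_{\rm av}\le\delta_k.\tag{S3}$$

*Proof of Theorem 1(ii).* The operator $P_{k,r}D_i^{(k)}$ is a contraction supported within distance $r$ of $i$. Taking $2^k\approx\sqrt r$ gives such contractions $D_i^{[r]}$ with

$$\|\bar D_i-D_i^{[r]}\|_{\rm av}\le Ce^{-c\sqrt r}.\tag{S4}$$

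The long-time average of $C_{ii}$ is $\|\bar q_i\|_{\rm av}^2$. Following Mazur [21], we use $\|D_i\|_2=1/2$ and $\tau(q_iD_i)=1/4$ to write

$$\|\bar q_i\|_2\ge2\tau(q_i\bar D_i)\ge\tfrac12-2\|\bar D_i-D_i\|_2.$$

When $i$ has level at least $k$, we have $D_i=D_i^{(k)}$. So (S3) gives $\|\bar q_i\|_{\rm av}\ge\frac12\sqrt{p_k}-2\delta_k$, which is positive for large $k$. $\square$

## Double occupancies determine the charge

Let $I$ be an interval and $Z\subset I$ a set of *constrained* sites. Restrict the Hamiltonian (1) on $I$ to states with no doublon on $Z$. This is the form that $H^{(k)}$ takes between two consecutive walls. Its parameters are the $U_i$ with $i\in I\setminus Z$. In this subsection, bars and $\tau$ refer to this system, and $N$ is its particle number.

The set $Z$ divides $I$ into $|Z|+1$ *compartments*, some possibly empty. Fix an integer $m\ge1$. Call a compartment *short* if it has fewer than $m$ sites, and let $s$ be the number of short compartments.

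**Lemma 4.** *For almost every $U$ the $\bar D_i$ commute, and there is a polynomial $\Phi$, with coefficients measurable in $U$, such that*

$$N-\Phi(\bar D)=R+R',\qquad\|R\|\le4ms,\qquad\|R'\|_2\le C|I|^{3/2}e^{-cm}.$$

The lemma is specific to model (1). In model (2) each multiplet of the second $SU(2)$ contains different particle numbers with identical energies.

*Proof. Step 1: equal gradients.* Let $F_N(E,U)$ be the characteristic polynomial in the $N$-particle sector. Factor all the $F_N$ into irreducible polynomials over $\mathbb C$, monic in $E$.

Outside a null set of $U$, the factors have simple roots and distinct factors have no common root. There the eigenvalues are locally analytic with constant multiplicity. By first-order perturbation theory, $\bar D_i$ acts on the eigenspace of $E$ as the scalar $\partial E/\partial U_i$. In particular, the $\bar D_i$ commute.

Two analytic branches have equal gradients either on a null set or identically. In the second case they differ by a constant, and their irreducible polynomials agree after a shift of $E$. Call such factors *twins*. For almost every $U$, equal gradients thus occur only for twins.

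It remains to show that most factors of $F_N$ have twins in $F_{N'}$ only when $|N-N'|\le4ms$.

*Step 2: reductions.* Consider a Hermitian matrix $A_0+\sum_iU_iD_i$ on a span of Fock states. The top-degree part of its characteristic polynomial is $\prod(E-U\cdot d)$. The product runs over the Fock states, and $d$ is the 0/1 vector of doublon positions. The top-degree part of any monic factor $f$ is a subproduct. Write ${\rm supp}\,f$ for the set of $d$ that occur in it.

Given a real vector $\xi$ and a number $a$, substitute $U\to U+\lambda\xi$ and $E\to E+\lambda a$. Let $f^{\xi,a}$ be the leading coefficient in $\lambda$, normalized to be monic. This operation is multiplicative and commutes with shifts of $E$. It sends the characteristic polynomial to that of the matrix compressed to $\xi\cdot d=a$.

Moreover, the top-degree part of $f^{\xi,a}$ consists of those linear factors of the top-degree part of $f$ that have $\xi\cdot d=a$. Indeed, the $\lambda$-degree of $f$ is at least the number of the other linear factors. The same is true for the cofactor of $f$, and equality holds for their product. Hence equality holds for $f$.

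*Step 3: labels.* Take $\xi=\mathbf 1=(1,\dots,1)$, which compresses to states with $a$ doublons. The remaining hops exchange a singlon with a holon or with a doublon, so they preserve the order of holons and doublons.

The doublons divide $I$ into $a+1$ *gaps*, some possibly empty. The numbers $h=(h_G)$ of holons in the successive gaps $G$ are conserved. The compressed matrix is therefore a direct sum of blocks $K_h$, and

$$N=|I|+a-\sum_Gh_G.\tag{S5}$$

Each Fock state has a label $(d,h)$. We give an irreducible factor $f$ of $F_N$ the label $(d,h)$, with $h$ in sector $N$, if some irreducible factor $g$ of $f^{\mathbf1,a}$ divides $\det(E-K_h)$ and has $d\in{\rm supp}\,g$.

Call a Fock state *regular* if every run of $m$ unconstrained sites contains the consecutive pattern doublon, singlon, doublon. The fraction of irregular states is at most $|I|(31/32)^{\lfloor m/3\rfloor}$. Call $f$ regular if it shares a label with a regular Fock state.

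The irregular factors of $F_N$, counted with multiplicity, have total degree at most the number of irregular Fock states in that sector. To see this, reduce their product for each $a$, and distribute its irreducible factors among the polynomials $\det(E-K_h)$. In the part assigned to $h$, the multiplicity of $E-U\cdot d$ is at most the number of Fock states labeled $(d,h)$. It vanishes if one of those states is regular.

*Step 4: moving a doublon.* Suppose an irreducible $g$ divides $\det(E-K_h)$ and, after a shift of $E$, also $\det(E-K_{h'})$. Every $d\in{\rm supp}\,g$ then satisfies $|G|\ge\max(h_G,h'_G)$ for all its gaps.

Take $d\in{\rm supp}\,g$, a doublon at $y$, and an unconstrained neighbor $z$ of $y$ that lies in a gap $G$. Let $d'$ be $d$ with the doublon moved from $y$ to $z$. We claim:

(a) If $|G|>\min(h_G,h_G')$, then $d'\in{\rm supp}\,g$.

(b) $h_G=0$ if and only if $h'_G=0$.

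Reduce $g$ with $a=\xi\cdot d$, where $\xi$ is generic subject to $\xi_y=\xi_z$. Only $d$ and $d'$ survive. Set $U_y=x$ and all other $U_i=0$. For $h$, and likewise for $h'$, the reduced factor divides the characteristic polynomial of a matrix

$$\begin{pmatrix}A+x&B^\dagger\\B&A'\end{pmatrix}.$$

Here $B$ moves the doublon, and $B^\dagger B$ projects onto a singlon at $z$. The matrix $A$ describes singlons hopping inside the gaps of $d$. They cannot pass each other, so they are free spinless fermions with a spectator sequence of spins. Let $\alpha_z$ be the spinless annihilation operator at $z$.

If an eigenvector $\psi$ of $A$ satisfies $\alpha_z\psi=0$, then $[A,\alpha_z]\psi=0$. Since $z$ is an end of $G$, the next site of $G$ is also empty in $\psi$. By induction, $G$ has no singlons. In the same way, $\alpha_z^\dagger\psi=0$ implies that $G$ has no holons.

For (a), we may assume $|G|>h_G$. Suppose $d'\notin{\rm supp}\,g$. Then the sum of the roots of the reduced factor has slope in $x$ equal to their number. By the Hellmann–Feynman theorem, each slope is the weight of an eigenvector in the block $d$. So each slope is one, and some eigenvector $\psi$ lies entirely in that block. It is an eigenvector of $A$ with $B\psi=0$. Hence $G$ has no singlons, a contradiction.

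For (b), the reduced factor has a root $x+e+\beta/x+o(1/x)$ as $x\to\infty$. By second-order perturbation theory, $\beta$ is the expectation of $B^\dagger B$ in a normalized eigenvector of $A$. Thus $\beta=1$ exactly when $G$ has no holons. The root is the same for $h$ and $h'$ up to a constant, which proves (b).

*Step 5: comparing holon numbers.* Let $f$ be a regular factor of $F_N$, with a label $(d,h)$ shared by a regular state, and let $g$ be as in Step 3. If $f$ has a twin in $F_{N'}$, then a shift of $g$ divides some $\det(E-K_{h'})$ in sector $N'$, with the same number of doublons. We show that $h_G=h'_G$ for two kinds of gaps of $d$.

First, let $G$ border a doublon and contain no constrained site. If $h_G\ne h'_G$, then (a) lets us move that doublon into $G$ while staying in ${\rm supp}\,g$. This can be repeated indefinitely, which is impossible.

Second, let $G$ lie between two doublons and contain exactly one constrained site, whose left compartment is not short. We may assume $|G|\ge2$. Indeed, if $|G|=1$, regularity gives a singlon between two doublons in that compartment. Use (a) to move each doublon to its right in the compartment one step left, starting with the nearest. This enlarges $G$.

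Now $G$ has an unconstrained end, so (b) applies. If $h_G\ne h'_G$, both are positive, and the larger is at least two. Hence $|G|\ge2$ throughout ${\rm supp}\,g$, and $G$ always has an unconstrained end. Again (a) shrinks $G$ indefinitely, which is impossible.

It remains to bound the other gaps. By regularity, a compartment without doublons is short. So every constrained site in one of these gaps borders a short compartment, and there are at most $2s$ such sites. Again by regularity, a gap with $j\ge1$ constrained sites has length at most $(j+1)m\le2jm$. The one case left is that $I$ is a single compartment with no doublon, and then $|I|<m$ and $s=1$.

The other gaps therefore have total length at most $4ms$. By (S5), $|N-N'|\le4ms$.

*Step 6: conclusion.* To each gradient that occurs, assign the least particle number with which it occurs. Let $\Phi$ interpolate these finitely many values. On eigenvectors of regular factors, $|N-\Phi(\bar D)|\le4ms$. On the others it is at most $2|I|$, and their fraction was bounded in Step 3. $\square$

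## Boundedness of the width

We prove Theorem 1(i). Write $\mathcal V(A)=L^{-1/2}\|A-\tau(A)\|_{\rm av}$. If $A-A'$ commutes with $H$, then $L^{-1/2}\|A(t)-A\|_{\rm av}\le2\mathcal V(A')$ for all $t$.

*Decomposition of $X$.* Extend the levels independently to all of $\mathbb Z$. Call $z$ a *$k$-defect* if $z$ and some site in $(z,z+k^2]$ both have level at least $k$. The *score* of $z$ is the largest such $k$, or zero if there is none. For an interval $c$, let $x(c)$ be its leftmost site of maximal score.

The stage-$k$ walls divide the chain into *cells*, each starting at a wall or at site 1. Every stage-$k$ cell lies in a stage-$(k+1)$ cell. Call a stage-$k$ cell *oversized* if it is longer than $\ell_k=2^kk^2$. Averaged over disorder and Fock states, a given site lies in an oversized cell with probability at most $Ce^{-ck^2}$.

Let $\phi_k(i)=x(c)$ if the stage-$k$ cell $c$ of $i$ is not oversized, and let $\phi_k(i)=i$ otherwise. This is an operator, diagonal in the Fock basis and supported within distance $\ell_k$ of $i$. With $X_k=\sum_i\phi_k(i)q_i$ and $k_*=\lfloor\frac1{10}\log_2L\rfloor$,

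$$X=(X-X_1)+\sum_{k=1}^{k_*-1}(X_k-X_{k+1})+X_{k_*}.$$

By (S1), $\mathcal V(X-X_1)\le C$.

The last term is conserved by $H^{(k_*)}$ on states with no oversized cell, and $\|X_{k_*}\|\le L^2$. Apply Lemma 1 as in the proof of Lemma 3:

$$\|X_{k_*}(t)-X_{k_*}\|_{\rm av}\le CL^4(1+|t|)\,u_{k_*}^{-1/4}+CL^3e^{-ck_*^2}.$$

This tends to zero as $L\to\infty$ at fixed $t$.

For the $k$-th term of the sum, put $\ell=\ell_{k+1}$. Divide the chain into blocks $\mathcal B$ of length $\ell$, and let $\mathcal B^+$ be $\mathcal B$ enlarged by $\ell$ on each side. Sites with an oversized cell at stage $k$ or $k+1$ contribute at most $C\ell^Ce^{-ck^2}$ to $\mathcal V$, by (S1). This is summable in $k$. The rest of $X_k-X_{k+1}$ is $\sum_{\mathcal B}Y_{\mathcal B}$, where

$$Y_{\mathcal B}=\sum_{c\subset c'}P_{cc'}\,\big[x(c)-x(c')\big]\sum_{i\in c}q_i.$$

Here $c$ starts in $\mathcal B$, and $P_{cc'}$ projects onto states in which $c$ and $c'$ are non-oversized cells of stages $k$ and $k+1$. The operator $Y_{\mathcal B}$ is supported in $\mathcal B^+$, and $\|Y_{\mathcal B}\|\le2\ell^2$.

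At each stage, $O(1)$ blocks have $\mathcal B^+$ touching a chain end. Over all stages they contribute $O(\ell_{k_*}^2)=o(\sqrt L)$ in norm, so we drop them.

*Replacing charges by double occupancies.* Apply Lemma 4, with $m=k^2$, to the interior of each cell $c$. The constrained sites are those of level at least $k$, and $s$ is the number of $k$-defects in $c$. Replace the particle number of the interior by $\Phi$.

On the range of $P_{cc'}$, the time averages inside $c$ equal the $D_i^{(k)}$. The projector $P_{cc'}$ is itself a polynomial in the operators $D_j=D_j^{(k)}$ of level at least $k$. So the replacement turns $Y_{\mathcal B}$ into a polynomial $\Psi_{\mathcal B}(D^{(k)})$ in the $D_i^{(k)}$, $i\in\mathcal B^+$. This operator is still supported in $\mathcal B^+$.

Define the size of a polynomial as the sum, over monomials, of the degree times the modulus of the coefficient. The coefficients of $\Psi_{\mathcal B}$ depend only on the levels and on the $U_i$ of level below $k$. Hence there is a number $\Lambda_k\ge1$, depending only on $\nu,\varepsilon,u_1,\dots,u_{k-1}$, such that the size exceeds $\Lambda_k$ with probability at most $\ell^{-10}$. On that event we reset $\Psi_{\mathcal B}=0$.

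We now fix

$$\delta_k=\min\big\{e^{-2^k},\ \delta_{k-1}/2,\ (2^k\ell\Lambda_k)^{-2}\big\},\qquad\delta_0=1,$$

and then $u_k$. This completes the inductive choice of the thresholds.

To bound the replacement error, let $\mathsf n$ be the number of sites in $\mathcal B^+$ with score at least $k$. If $\mathsf n=0$, every $R$ vanishes. If $\mathsf n=1$, a cell with $s>0$ contains the only such site, and then $x(c)=x(c')$. So the terms $R$ contribute an operator of norm at most $4k^2\ell\,\mathsf n$, which vanishes unless $\mathsf n\ge2$.

Two defects, together with their partners, involve either four distinct sites or three sites close together. A union bound gives

$$\mathbb E\,\mathsf n(\mathsf n-1)\le C\ell^2\Big(\sum_{j\ge k}j^2p_j^2\Big)^2+C\ell\Big(\sum_{j\ge k}j^2p_j\Big)\Big(\sum_{j\ge k}j^2p_j^2\Big)\le Ck^84^{-k}.$$

The terms $R'$ contribute $C\ell^Ce^{-ck^2}$ in $\|\cdot\|_{\rm av}$, and the reset contributes $C\ell^{-3}$. Altogether $\|Y_{\mathcal B}-\Psi_{\mathcal B}(D^{(k)})\|_{\rm av}^2\le Ck^{16}$. There are at most $L/\ell$ blocks, so (S1) gives

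$$\mathcal V\Big(\sum_{\mathcal B}\big[Y_{\mathcal B}-\Psi_{\mathcal B}(D^{(k)})\big]\Big)\le Ck^{7}2^{-k/2}.\tag{S6}$$

*Passing to conserved operators.* Fix an order of the factors in each monomial. Then $\Psi_{\mathcal B}(\bar D)$ commutes with $H$. For families of contractions,

$$\|\Psi_{\mathcal B}(A)-\Psi_{\mathcal B}(A')\|_2\le\Lambda_k\sum_{i\in\mathcal B^+}\|A_i-A_i'\|_2.$$

Pass from $D^{(k)}$ to $\bar D$ through the approximants $D^{[r]}$ with $r=r_0,2r_0,4r_0,\dots$, where $r_0=\lceil1/\delta_k\rceil$. By (S3) and (S4), the step that ends at $r$ changes $\Psi_{\mathcal B}$ by at most $C\ell\Lambda_k/r$ in $\|\cdot\|_{\rm av}$. The change is supported within distance $r$ of $\mathcal B^+$. Applying (S1) to each step,

$$\mathcal V\Big(\sum_{\mathcal B}\big[\Psi_{\mathcal B}(D^{(k)})-\Psi_{\mathcal B}(\bar D)\big]\Big)\le C\ell\Lambda_k\sum_rr^{-1/2}\le C\ell\Lambda_k\sqrt{\delta_k}\le C2^{-k}.\tag{S7}$$

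The bounds (S6) and (S7) are summable in $k$ and do not depend on $t$ or $L$. Letting $L\to\infty$ at fixed $t$ gives $\sigma(t)\le C$. $\square$

## Entanglement growth

We prove Theorem 1(iii). Consider the sites that have level at least $k$, have two neighbors of level $0$, and are doubly occupied in the initial state. Let $r_k$ be the distance from the cut to the nearest such site on its right, or to the chain end. Its mean is at most $C2^k$.

Apply Lemma 1 with $J$ equal to this one site. The evolved state is within $C(1+|t|)/u_k$ of a state that factorizes there, and so has Schmidt rank at most $4^{r_k}$ across the cut.

Let $k_0\ge1$ be minimal with $e^{2^{k_0}}\ge C^2(1+|t|)^2$. For $k\ge k_0$, the Schmidt weight beyond the $4^{r_k}$ largest values is at most $e^{-2^k}$. Group the Schmidt values by these ranks. The entropy is at most the entropy of the group weights plus the mean logarithm of the group sizes:

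$$S\le C+\Big(r_{k_0}+\sum_{k\ge k_0}e^{-2^k}r_{k+1}\Big)\ln4.$$

The mean of this expression is at most $C2^{k_0}\le C\ln(2+|t|)$. $\square$

## Transport through imperfect plugs

From here on, constants are absolute and $q_i$ is either the charge or the spin density. Let $M_x=\sum_{i>x}q_i$.

A *plug* in a block of $b$ consecutive sites consists of a marked bond $(x,x+1)$, a projector $\Pi$ and an operator $K=\Pi K$. Both operators are even, commute with $\sum_iq_i$, and are supported on the block without its two end sites. We require

$$\tau(\Pi)\ge\theta,\qquad\|K\|\le\kappa,\qquad\|[H,\Pi]\|\le\delta,\qquad\|\Delta\|\le\delta,$$

where $\Delta=\Pi[H,M_x]+[H,K]$ and $0<\theta\le1/2$.

**Lemma 5.** *Divide the chain into blocks of $b$ sites. If each independently holds a plug with probability $p$, then*

$$\sigma_L(t)\le C(1+\kappa)\,\theta^{-4}\,(b/p)\,(1+\delta|t|).$$

*Proof.* Fix the disorder and number the plugs from left to right, with marked positions $x_k$. Add trivial plugs, with $\Pi=1$ and $K=0$, at $x=0$ and $x=L$. For $k<l$ put

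$$P_{kl}=\Pi_k\Pi_l\prod_{k<j<l}(1-\Pi_j),\qquad d_{kl}=x_l-x_k,\qquad\tilde M_l=M_{x_l}+K_l.$$

Define $Y=\sum_{k<l}d_{kl}P_{kl}\tilde M_l$. For each $y$, the $P_{kl}$ with $x_k\le y<x_l$ sum to one. Since $X=\sum_{y=0}^{L-1}M_y$,

$$X-Y=\sum_{k<l}P_{kl}\Big[\sum_{x_k<i\le x_l}(i-x_k)q_i-d_{kl}K_l\Big].\tag{S8}$$

Let $Y^{(j)}$ and $P^{(j)}_{kl}$ be defined with plug $j$ omitted from the list. Then

$$Y-Y^{(j)}=\sum_{k<j<l}d_{kj}\,P^{(j)}_{kl}\,\Pi_j(\tilde M_j-\tilde M_l).$$

The terms of $H$ inside block $j$ commute with $Y^{(j)}$, with $P_{kl}^{(j)}$ and with $\tilde M_l$. The terms that lie inside no plugged block commute with $Y$. Hence

$$[H,Y]=\sum_{k<j<l}d_{kj}\,P^{(j)}_{kl}\Big([H,\Pi_j](M_{x_j}-\tilde M_l)+\Delta_j\Big).\tag{S9}$$

In (S8) and (S9), the term with given $(k,l)$ is supported between blocks $k$ and $l$. Use Hölder's inequality for the norms $\|A\|_4=\tau\big((A^\dagger A)^2\big)^{1/4}$, together with $\|\sum f_iq_i\|_4\le2(\sum f_i^2)^{1/2}$. With $r=l-k$, the term in (S8) has $\|\cdot\|_2$ at most

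$$C(1+\kappa)\,r\,(1-\theta)^{r/4}\,d_{kl}^{3/2}.$$

The term in (S9) is at most $\delta$ times this.

For each $r$, apply (S1) with $\chi=r+1$, and use $\sum_kd_{k,k+r}^3\le r^3\sum_kd_{k,k+1}^3$. The distance from a site to the next plug has a geometric tail, so $\mathbb E\sum_kd_{k,k+1}^3\le CL(b/p)^2$.

Summing over $r$ bounds $\mathcal V(X-Y)$ by $C(1+\kappa)\theta^{-4}b/p$, and $\mathcal V([H,Y])$ by $\delta$ times that. Since $[H,Y]$ is traceless,

$$\sigma_L(t)\le2\mathcal V(X-Y)+|t|\,\mathcal V([H,Y]).\qquad\square$$

## Construction of plugs for the uniform law

The width is unchanged under $H\to-H$. Up to this sign and a constant, the interaction in each case of Theorem 2 is $\sum_iv_i(1-P_i)$. Here $v_i$ is uniform on $[0,w]$, with $w=W$ or $W/2$, and $P_i$ is an on-site projector on whose range $q_i$ is constant:

- In model (1), $P_i=D_i$.
- For charge in model (2), $P_i$ projects onto singlons.
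- For spin in model (2), $P_i$ projects onto holons and doublons.

The bond currents are orthonormal, so $\sigma_L(t)\le|t|$. For large $C$ this gives (4) whenever $w<[128(2n+3)]^2$. We therefore assume the opposite inequality.

Take blocks of $b=4n+5$ sites. A block is *good* if it consists of a core of $2n+3$ sites with $v_i\ge w/2$, then $n$ buffer sites on each side with $v_i\le w/(64n)$, and then two arbitrary end sites. This has probability $p=2^{-(2n+3)}(64n)^{-2n}$.

Let $P$ be the product of the $P_i$ over the core. For $0\le r\le n$, let $H_r$ contain the terms supported on the core and the $r$ nearest buffer sites on each side.

The interaction on the core has kernel ${\rm Ran}\,P$ and gap at least $w/2$. The other terms of $H_r$ have norms summing to at most $w/16$. This stays true if the hopping on each core bond $y$ is multiplied by a complex number $z_y$ with

$$|z_y|\le\varrho:=\frac w{128(2n+3)}.$$

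Let $\Pi_r$ be the Riesz projector of $H_r$ for the circle of radius $w/4$ around zero. It is analytic in $z$, and the resolvent series gives $\|\Pi_r-P\|\le1/3$. We take $\Pi=\Pi_n$ at $z_y=1$, so that $\theta=4^{-(2n+3)}$ is admissible.

*Lifetime.* Let $T_r$ be the hopping on the two bonds leaving the support of $H_r$, so $\|T_r\|\le4$. Let $e_r=\|\Pi_r-\Pi_{r-1}\|$. For $r\ge1$, $T_r$ commutes with $\Pi_{r-1}$, and hence

$$[H,\Pi_r]=[T_r,\Pi_r-\Pi_{r-1}].$$

For $r<n$ this also equals $[H_{r+1},\Pi_r]$. The compression of $H_{r+1}$ to ${\rm Ran}\,\Pi_r$ is at most $w/16$, while $H_{r+1}\ge7w/16$ on ${\rm Ran}(1-\Pi_{r+1})$. The Davis–Kahan $\sin\Theta$ theorem [22] bounds the distance between the two projectors, which have equal rank, by the residual divided by this separation. Thus

$$e_{r+1}\le\frac4w\,\|[H_{r+1},\Pi_r]\|\le\frac{32}w\,e_r.$$

In the same way $e_1\le32/w$. Therefore $e_n\le(32/w)^n$ and $\|[H,\Pi]\|\le8(32/w)^n$.

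*Transmission.* Mark the bond $(x,x+1)$ at the right edge of the core. Let

$$\Omega_r=\Pi_rP(P\Pi_rP)^{-1}$$

be Bloch's wave operator [23], with the inverse taken on ${\rm Ran}\,P$. It satisfies $\Omega_r=\Omega_rP=\Pi_r\Omega_r$ and $\Omega_r\Pi_r=\Pi_r$.

Put $K_r=\Omega_r[M_x,\Pi_r]$ and $K=K_n$. Only the right buffer contributes to this commutator, so $\|K\|\le Cn$ and $\|K_n-K_{n-1}\|\le Cne_n$. Since $\Pi M_x+K=\Omega_nM_x\Pi$,

$$\Delta=[H_n,\Omega_nM_x\Pi_n]+[T_n,K_n-K_{n-1}].$$

The second term is at most $Cn(32/w)^n$.

Regard the first term as an analytic function of the $2n+2$ variables $z_y$. The part of $M_x$ beyond the buffer drops out of it, so it is bounded by $Cn^2w$ on the polydisc.

If some $z_y=0$, then $M_y$ commutes with $H_n$, $\Pi_n$ and $\Omega_n$. On ${\rm Ran}\,P$, the operators $M_x$ and $M_y$ differ by a constant. So $\Omega_nM_x\Pi_n=(M_y-{\rm const})\Pi_n$, which commutes with $H_n$.

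The function thus vanishes on every coordinate hyperplane. Dividing by $\prod_yz_y$ and using the maximum principle bounds its value at $z_y=1$ by

$$Cn^2w\,\varrho^{-(2n+2)}\le Cn^2w^{-n},$$

since $\varrho^2\ge w$.

Every good block therefore holds a plug with $\kappa\le Cn$ and $\delta\le Cn^2(32/w)^n$. Inserting these values and those of $b$, $p$ and $\theta$ into Lemma 5 gives (4), and proves Theorem 2. $\square$
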